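\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dHH}{\dot{\mathcal{H}}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[The cubic wave equation for rough data]{Global well-posedness of the defocusing cubic wave equation on $\R^{3+1}$ in $H^s$, $s>1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35L71, 42B37}

\begin{abstract}
We prove that the defocusing cubic wave equation in three space dimensions is globally well-posed in $H^s\times H^{s-1}$ for every $s>1/2$, with no symmetry or smallness assumption. The exponent $1/2$ cannot be lowered. In two dimensions we obtain the same result for every odd power $p\geq5$ and every $s$ above the scaling exponent. In the conformal cases, solutions with compactly supported data scatter.
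\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $u$ be a real-valued function on Minkowski space $\R^{n+1}$, let $\Box=\partial_t^2-\Delta$, and abbreviate $u[t]=(u(t),u_t(t))$. This paper concerns the defocusing Cauchy problem
\begin{equation}\label{nlw}
\Box u+u^p=0,\qquad u[0]=(f,g)\in\HH^s:=H^s(\R^n)\times H^{s-1}(\R^n).
\end{equation}
We assume throughout that
\begin{equation}\label{cases}
n=3,\ p=3,\qquad\text{or}\qquad n=2,\ p\in\{5,7,9,\dots\}.
\end{equation}
These are all the odd powers which are energy-subcritical and at least as large as the conformal power $\frac{n+3}{n-1}$. The first case is the one of most interest.

Smooth solutions conserve the energy
$$E(u[t])=\int\frac12u_t^2+\frac12|\nabla u|^2+\frac{u^{p+1}}{p+1}\,dx .$$
If $u$ is a solution, then so is
\begin{equation}\label{scaling}
u^N(t,x)=N^{-\frac2{p-1}}u\Big(\frac tN,\frac xN\Big).
\end{equation}
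This scaling multiplies the norm of $\dHH^s:=\dot H^s\times\dot H^{s-1}$ by $N^{s_c-s}$ and the energy by $N^{2s_c-2}$, where
$$s_c=\frac n2-\frac2{p-1}\in\big[\tfrac12,1\big).$$
For the cubic equation $s_c=1/2$. We also fix the exponents
$$q=\frac{n+1}2,\qquad r_0=2q'=\frac{2(n+1)}{n-1},\qquad r=q(p-1),$$
which satisfy $r_0\leq p+1\leq r$. For the cubic equation $q=2$ and $r_0=r=4$.

We call \eqref{nlw} globally well-posed in $\HH^s$ if, for all data in $\HH^s$ and all $T>0$, there is a unique solution with $u[\cdot]\in C([-T,T];\HH^s)$ and $u\in L^r([-T,T]\times\R^n)$, and this solution depends continuously on the data. The problem is locally well-posed for $s\geq s_c$ \cite{LS} and ill-posed for $0<s<s_c$ \cite{CCT}. For $s\geq1$ the solutions are global, by conservation of energy \cite{Jo,GV}. It has long been expected that they are global in the whole subcritical range, and this is our main result.

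\begin{theorem}[Global theory]\label{main}
Assume \eqref{cases}. Then \eqref{nlw} is globally well-posed in $\HH^s$ for every $s>s_c$. If $s_c<s<1$ and $\eps>0$, then
\begin{equation}\label{growth}
\|\nabla_{t,x}u(t)\|_{H^{s-1}}\leq C(1+|t|)^\eps,
\end{equation}
where $C$ depends only on $p$, $s$, $\eps$ and the $\HH^s$ norm of the data.
\end{theorem}

\begin{theorem}[Scattering]\label{scatter}
Let $(n,p)$ be $(3,3)$ or $(2,5)$, and let the data be compactly supported and belong to $\HH^s$ for some $s>1/2$. Then $u\in L^{p+1}(\R^{n+1})$, and there are free waves $u_\pm$ such that $\|u[t]-u_\pm[t]\|_{\dHH^{1/2}}\to0$ as $t\to\pm\infty$.
\end{theorem}

Our argument does not reach the endpoint $s=s_c$, and it relies on the nonlinearity being a polynomial.

Let us compare these statements with earlier work. For the cubic equation, Kenig, Ponce and Vega \cite{KPV} proved global well-posedness for $s>3/4$ by the Fourier truncation method of Bourgain \cite{Bo}. Gallagher and Planchon \cite{GP} gave another proof, Bahouri and Chemin \cite{BC} reached $s=3/4$, and Roy \cite{Roy} obtained $s>13/18$. Roy's is the best range known to us for general data in $\HH^s$. For \emph{radial} data, Dodson treated $s>1/2$ in \cite{D2}, and the critical space, with scattering, in \cite{D3}. In two dimensions, results for $s$ close enough to $1$ go back to Fonseca \cite{Fo}.

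The idea of our proof comes from the paper of Keel and Tao \cite{KT} on wave maps in one space dimension. They apply a smoothing operator to a rescaled solution, and bound the resulting defect in a conservation law by a commutator estimate. This part of their argument developed into the $I$-method \cite{CKSTT}. The feature which matters here is that they use the \emph{pointwise} form of the conservation law, due to Pohlmeyer \cite{Po}. It controls the solution along characteristics, and this lets them estimate the commutator on the whole time interval at once, without iterating a local theory.

For \eqref{nlw} the pointwise energy identity bounds the integral of $u^{p+1}$ over every light cone. This flux bound is classical in the regularity theory of smooth solutions \cite{Jo,Gr}. We show that it also makes the solution a small potential for high frequency waves, over very long times. For example, if $v$ solves the cubic equation with energy $E$, and $z$ is a free wave of frequency about $M$, then
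\begin{equation}\label{model}
\int_0^T\!\!\int_{\R^3}v^2z^2\,dx\,dt\lesssim\log(2+MT)\Big(\frac EM\Big)^{1/2}\|z[0]\|_{\dHH^{1/2}}^2 .
\end{equation}
The part of an $\HH^s$ datum below frequency $M$ has energy $O(M^{2-2s})$, so the factor $E/M$ is small as soon as $s>1/2$.

The proof of \eqref{model} follows Tomas' proof \cite{To} of the restriction theorem, with the $L^1\to L^\infty$ bound replaced by a Schur test on cones. Weighted estimates of a similar form, for weights in Morrey classes, are due to Ruiz and Vega \cite{RV}. To control the high frequency waves produced by the low frequencies we use a finite descent in frequency, in the spirit of Dodson's long-time Strichartz estimates \cite{D1}.

In Section \ref{prelim} we reduce Theorem \ref{main} to an almost conservation law. The flux bounds are in Section \ref{flux-sec} and the linear estimates in Section \ref{linear-sec}; they are combined in Section \ref{proof-sec}. Theorem \ref{scatter} is proved in Section \ref{scatter-sec}.

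\section{Reduction to an almost conservation law}\label{prelim}

Fix a smooth radial function $0\leq m\leq1$ on $\R^n$ which equals $1$ for $|\xi|\leq1$ and vanishes for $|\xi|\geq2$. Let $P_M$ be the spatial Fourier multiplier with symbol $m(\xi/M)$, and put
$$P=P_1,\qquad Q_M=P_M-P_{M/2}.$$
Sums in $M$ run over powers of two, and $\jp x=(1+|x|^2)^{1/2}$. By a \emph{smooth solution} we mean the global solution of \eqref{nlw} with data in $C_c^\infty$.

We use two known results. The first is the Strichartz estimate \cite{St,KT2}: if
\begin{equation}\label{duhamel}
\psi(t)=e^{-it|\nabla|}\psi(0)+i\int_0^te^{-i(t-t')|\nabla|}|\nabla|^{-1}F(t')\,dt',
\end{equation}
then on any time interval containing $0$
\begin{equation}\label{strichartz}
\|\psi\|_{L^\infty_t\dot H^{1/2}}+\|\psi\|_{L^{r_0}_{t,x}}\lesssim\|\psi(0)\|_{\dot H^{1/2}}+\|F\|_{L^{r_0'}_{t,x}} .
\end{equation}
The second is the subcritical local theory, a standard consequence of \eqref{strichartz} and the fractional Leibniz rule; see \cite{LS}.

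\begin{proposition}[Local theory]\label{local}
Let $s_c<s<1$ and $A>0$. There is $T=T(A)>0$ such that, for all data of $\HH^s$ norm at most $A$, the problem \eqref{nlw} has a unique solution with $u[\cdot]\in C([0,T];\HH^s)$ and $u\in L^r([0,T]\times\R^n)$. The solution map is Lipschitz from this ball into both spaces.
\end{proposition}

The a priori estimate which we need is the following. Its point is that $k$ is arbitrary.

\begin{theorem}\label{almost}
Let $s_c<s<1$ and let $k\geq1$ be an integer. There are $\delta_0>0$ and $C>0$, depending only on $p,s,k$, with the following property. If $0<\delta\leq\delta_0$ and $u$ is a smooth solution with
\begin{equation}\label{small}
E(Pu[0])+\|(1-P)u[0]\|_{\dHH^s}^2\leq\delta^2,
\end{equation}
then for $0\leq t\leq\delta^{-k}$ we have
\begin{align}
|E(Pu[t])-E(Pu[0])|&\leq\delta^{5/2},\label{low-concl}\\
\|(1-P)u[t]\|_{\dHH^s}&\leq C\delta\log(1/\delta).\label{high-concl}
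\end{align}
\end{theorem}

We postpone the proof and first deduce Theorem \ref{main}. We may suppose that $s<1$ and $t\geq0$. Let $u$ be a smooth solution with $\|u[0]\|_{\HH^s}\leq A$, and allow constants to depend on $A$.

Put $\sigma=\frac n2-\frac n{p+1}$. Since $(p+1)(\sigma-s_c)=2-2s_c$, we have $(p+1)(\sigma-s)_+\leq2-2s$. The embedding $H^\sigma\subset L^{p+1}$ therefore gives, for $N\geq1$,
$$E(P_Nu[0])\lesssim N^{2-2s},\qquad\|(1-P_N)u[0]\|_{\dHH^s}\lesssim1 .$$
As $P(u^N)=(P_Nu)^N$, the rescaled solution $u^N$ satisfies \eqref{small} with $\delta=C_AN^{s_c-s}$.

Given $\eps>0$, choose $k$ so that $k(s-s_c)\geq2+1/\eps$. For $N\geq N_0(A,p,s,k)$ we then have $\delta\leq\delta_0$ and $\delta^{-k}\geq N^{1+1/\eps}$. Applying Theorem \ref{almost} to $u^N$ and scaling back, we find
$$E(P_Nu[t])\lesssim N^{2-2s},\qquad\|(1-P_N)u[t]\|_{\dHH^s}\lesssim\log N\qquad\text{for }0\leq t\leq N^{1/\eps}.$$
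The choice $N=\max(N_0,t^\eps)$ proves \eqref{growth} for smooth solutions. Integrating $P_Nu_t$ in time, we also get
\begin{equation}\label{apriori}
\|u[t]\|_{\HH^s}\lesssim(1+t)^{1+\eps}.
\end{equation}

Now approximate general data in $\HH^s$ by data in $C_c^\infty$, and fix $T>0$. By \eqref{apriori} the approximating solutions stay in a fixed ball of $\HH^s$ on $[0,T]$. Finitely many applications of Proposition \ref{local} show that they converge on $[0,T]$ to a solution, which is unique and depends continuously on the data. The bound \eqref{growth} passes to the limit. This proves Theorem \ref{main}, given Theorem \ref{almost}.

\section{The pointwise energy identity, and flux bounds}\label{flux-sec}

In this section and the next, $T>0$ is arbitrary and spacetime norms are taken on the slab $S=[0,T]\times\R^n$. No implicit constant depends on $T$.

\begin{definition}
For a Borel function $b$ on $S$, let
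$$\|b\|_\FF=\sup_\tau\Big(\int_{\R^n}|b(\tau(x),x)|^r\,dx\Big)^{1/r},$$
where $\tau$ ranges over all $1$-Lipschitz functions from $\R^n$ to $[0,T]$.
\end{definition}

This norm is invariant under spatial translations. Hence spatial convolution with an integrable kernel is bounded on $\FF$.

Fix a function $\rho$ on $\R^n$ such that
$$\rho(x)\sim\jp x^{-n-1},\qquad\int\rho=1,\qquad\operatorname{supp}\hat\rho\subset\{|\xi|\leq1/4\}.$$
For instance, take a multiple of $\jp x^{-n-1}*|\zeta|^2$, where $\zeta\neq0$ is a Schwartz function with Fourier support in $\{|\xi|\leq1/8\}$. If $w$ has Fourier support in $\{|\xi|\leq2\}$, then $w=P_2w$, and Jensen's inequality gives the pointwise bound
\begin{equation}\label{jensen}
|w|^\ell\lesssim\rho*|w|^\ell\qquad(1\leq\ell<\infty).
\end{equation}

Let $u$ be a smooth solution and let $v=Pu$. Then
\begin{equation}\label{v-eq}
\Box v+v^p=R,\qquad R:=v^p-P(u^p).
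\end{equation}
We measure the failure of the energy identity for $v$ by
$$I(T)=\|\rho*(v_tR)\|_{L^1(S)} .$$
The convolution with $\rho$ loses nothing, because of \eqref{jensen}, and in Section \ref{proof-sec} it will remove the worst term of $v_tR$.

\begin{lemma}\label{flux}
We have $|E(v[t])-E(v[0])|\leq I(T)$ for $0\leq t\leq T$. If $E_*:=E(v[0])+I(T)$ is at most $1$, then
$$\|v\|_\FF+\|v_t\|_\FF\lesssim E_*^{1/(p+1)} .$$
\end{lemma}

\begin{proof}
Let $e=\frac12v_t^2+\frac12|\nabla v|^2+\frac1{p+1}v^{p+1}$. By \eqref{v-eq},
$$\partial_te-\operatorname{div}(v_t\nabla v)=v_tR .$$
Convolve this identity with $\rho$ and integrate over $\{0\leq t\leq\tau(x)\}$. We obtain
\begin{equation}\label{flux-id}
\Big|\int\big[\rho*e+\nabla\tau(x)\cdot\rho*(v_t\nabla v)\big](\tau(x),x)\,dx-E(v[0])\Big|\leq I(T).
\end{equation}
Constant functions $\tau$ give the first claim.

For any fixed vector $\omega$ with $|\omega|\leq1$,
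$$e+v_t\,\omega\cdot\nabla v\geq\tfrac12(v_t+\omega\cdot\nabla v)^2+\tfrac1{p+1}v^{p+1}.$$
For each $x$, use this with $\omega=\nabla\tau(x)$, and apply \eqref{jensen} at time $\tau(x)$ to $v$ and to $v_t+\omega\cdot\nabla v$. Then \eqref{flux-id} yields
$$\int\big[(v_t+\nabla\tau\cdot\nabla v)^2+v^{p+1}\big](\tau(x),x)\,dx\lesssim E_* .$$
By the first claim and Bernstein's inequality, $\|v\|_\infty\lesssim E_*^{1/(p+1)}$ and $\|\nabla_{t,x}v\|_\infty\lesssim E_*^{1/2}$. Since $r\geq p+1$ and $E_*\leq1$, both $v$ and $v_t+\nabla\tau\cdot\nabla v$ have $L^r$ norm $O(E_*^{1/(p+1)})$ on the graph of $\tau$. This bounds $\|v\|_\FF$. Finally $\|\nabla v\|_\FF=\|\nabla P_2v\|_\FF\lesssim\|v\|_\FF$, and the bound for $v_t$ follows.
\end{proof}

\section{Weighted estimates for the linear wave equation}\label{linear-sec}

For a weight $V\geq0$ on $S$ and a frequency $M>0$, set
$$[V]_M=\sup_{(t_0,x_0)\in\R^{n+1}}\int_S\frac{V(t,x)^q}{\jp{M(|t-t_0|-|x-x_0|)}^2}\,dx\,dt .$$
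We claim that
\begin{equation}\label{bracket}
\big[\,|b|^{p-1}\big]_M\leq\|b\|_{L^r}^r,\qquad\big[\,|b|^{p-1}\big]_M\lesssim M^{-1}\|b\|_\FF^r .
\end{equation}
The first bound is clear. For the second, extend $b$ by zero outside $S$, and substitute $t=t_0\pm|x-x_0|+\sigma$ in the region $\pm(t-t_0)\geq0$. For fixed $\sigma$, the part of this cone lying in $S$ is contained in the graph of a $1$-Lipschitz function with values in $[0,T]$. So the $x$ integral of $|b|^r$ is at most $\|b\|_\FF^r$, and it remains to integrate $\jp{M\sigma}^{-2}$ in $\sigma$.

\begin{lemma}\label{tomas}
Let $\chi$ be a smooth radial function supported in $\{1/2\leq|\xi|\leq2\}$, let $\chi_M$ be the multiplier with symbol $\chi(\xi/M)$, and let $\Sigma$ be either $\R$ or $[0,\infty)$. Define
$$\TT F(t)=\int_0^T1_\Sigma(t-t')\,e^{-i(t-t')|\nabla|}|\nabla|^{-1}\chi_MF(t')\,dt' .$$
Then for all weights $V_1,V_2\geq0$,
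$$\|V_1^{1/2}\,\TT\,V_2^{1/2}\|_{L^2(S)\to L^2(S)}\lesssim\log(2+MT)\,\big([V_1]_M[V_2]_M\big)^{\frac1{2q}} .$$
\end{lemma}

\begin{proof}
By truncation we may assume that the weights are bounded. The convolution kernel $k(\sigma,y)$ of $e^{-i\sigma|\nabla|}|\nabla|^{-1}\chi_M$ obeys
\begin{equation}\label{kernel}
|k(\sigma,y)|\lesssim M^{n-1}\jp{M\sigma}^{-\frac{n-1}2}\jp{M(|\sigma|-|y|)}^{-2}.
\end{equation}
To see this, scale to $M=1$ and use polar coordinates in $\xi$. The Fourier transform of surface measure on the sphere has the form $\sum_\pm e^{\pm i|y|}c_\pm(|y|)$, with symbols $c_\pm$ of order $-\frac{n-1}2$. Integration by parts in $|\xi|$ gives $|k|\lesssim\jp y^{-(n-1)/2}\jp{|\sigma|-|y|}^{-3}$. Since $\jp\sigma\lesssim\jp y\jp{|\sigma|-|y|}$ and $n\leq3$, this implies \eqref{kernel}.

Write $\TT=\sum_\lambda\TT_\lambda$, where $\lambda=1,2,4,\dots$ and $\TT_\lambda$ is the part of the integral on which $\lambda\leq\jp{M(t-t')}<2\lambda$. At most $O(\log(2+MT))$ terms are nonzero. In $\TT_\lambda$ the difference $t-t'$ lies in a set of measure $O(\lambda/M)$. By Plancherel's theorem in $x$ and Young's inequality in $t$,
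\begin{equation}\label{end0}
\|\TT_\lambda\|_{L^2\to L^2}\lesssim\lambda M^{-2}.
\end{equation}

Next let $k_\lambda$ be the spacetime kernel of $\TT_\lambda$, and let $\alpha,\beta$ denote points of $S$. By Cauchy--Schwarz,
\begin{align*}
|\langle V_1^{q/2}\TT_\lambda V_2^{q/2}F,G\rangle|^2\leq{}&\iint|k_\lambda(\alpha-\beta)|\,V_1(\alpha)^q\,|F(\beta)|^2\,d\alpha\,d\beta\\
&\times\iint|k_\lambda(\alpha-\beta)|\,V_2(\beta)^q\,|G(\alpha)|^2\,d\alpha\,d\beta .
\end{align*}
Together with \eqref{kernel} this gives
\begin{equation}\label{end1}
\|V_1^{q/2}\TT_\lambda V_2^{q/2}\|_{L^2\to L^2}\lesssim(\lambda M^{-2})^{-\frac{n-1}2}\big([V_1]_M[V_2]_M\big)^{1/2}.
\end{equation}

Apply the three lines lemma to the family $V_1^{qz/2}\TT_\lambda V_2^{qz/2}$, with the convention $0^z=0$. It obeys \eqref{end0} for $\operatorname{Re}z=0$ and \eqref{end1} for $\operatorname{Re}z=1$. At $z=1/q$ the resulting exponent of $\lambda M^{-2}$ is
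$$1-\frac1q-\frac{n-1}{2q}=0 .$$
Hence $\|V_1^{1/2}\TT_\lambda V_2^{1/2}\|\lesssim([V_1]_M[V_2]_M)^{1/(2q)}$, and we sum in $\lambda$.
\end{proof}

We now introduce the norms used in the nonlinear argument.

\begin{definition}
For functions on $S$, let
\begin{align*}
\|b\|_Y&=\inf\{\|b_1\|_\FF+\|b_2\|_{L^r}:\ b=b_1+b_2\},\\
\|w\|_Z&=\sup\{\||b|^{\frac{p-1}2}w\|_{L^2}:\ \|b\|_Y\leq1\},\\
\|w\|_X&=\|w[\cdot]\|_{L^\infty_t\dHH^{1/2}}+\|w\|_Z+\||\nabla|^{-1}w_t\|_Z .
\end{align*}
\end{definition}

The norms $Y$ and $Z$ are monotone in the absolute value of the function. All three norms are invariant under spatial translations, and spatial convolution with an integrable kernel is bounded on each of them. Taking $b\in L^r$ in the definition of $Z$, we see by duality that
\begin{equation}\label{Z-str}
\|w\|_{L^{r_0}}\leq\|w\|_Z .
\end{equation}
We also have the product estimate
\begin{equation}\label{product}
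\|b_1\cdots b_{p-1}w_1w_2\|_{L^1}\lesssim\|b_1\|_Y\cdots\|b_{p-1}\|_Y\|w_1\|_Z\|w_2\|_Z .
\end{equation}
Indeed, normalize each $\|b_i\|_Y$ to be $1$, bound each $|b_i|$ by $\sum_i|b_i|$, and use Cauchy--Schwarz.

\begin{proposition}\label{linear}
Let $K\leq1$ be a power of two. Suppose that $w$ and $F$ are real, smooth and rapidly decreasing in $x$, that $w[0]$ has Fourier support in $\{|\xi|\geq K\}$, and that
$$\Box w=(1-P_K)F,\qquad|F|\lesssim|b|^{\frac{p-1}2}|G|\qquad\text{on }S.$$
Then
\begin{equation}\label{lin1}
\|w\|_X\lesssim_K\log(2+T)\big(\|w[0]\|_{\dHH^{1/2}}+\|b\|_Y^{\frac{p-1}2}\|G\|_{L^2}\big).
\end{equation}
In particular, if $|F|\lesssim|b|^{p-1}|w'|$ for some function $w'$, then
\begin{equation}\label{lin2}
\|w\|_X\lesssim_K\log(2+T)\big(\|w[0]\|_{\dHH^{1/2}}+\|b\|_Y^{p-1}\|w'\|_Z\big).
\end{equation}
\end{proposition}

\begin{proof}
The function $\psi=w+i|\nabla|^{-1}w_t$ satisfies \eqref{duhamel} with $(1-P_K)F$ in place of $F$. We must bound it in $L^\infty_t\dot H^{1/2}$ and in $Z$. Normalize $\|b\|_Y=1$.

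Call $V=|c|^{p-1}$ a weight of the first kind if $\|c\|_\FF\leq2$, and of the second kind if $\|c\|_{L^r}\leq2$. Decompose $b=b_1+b_2$ as in the definition of $Y$, and split $F$ according to which of $|b_1|,|b_2|$ is larger. Treat the test weight in the definition of $Z$ in the same way. We may thus assume that $F=V_2^{1/2}G$, and it suffices to bound
$$\|\psi\|_{L^\infty_t\dot H^{1/2}}+\|V_1^{1/2}\psi\|_{L^2},$$
where each of $V_1,V_2$ is of one of the two kinds.

If $V$ is of the second kind, multiplication by $V^{1/2}$ maps $L^{r_0}$ to $L^2$ and $L^2$ to $L^{r_0'}$, by H\"older's inequality. Hence \eqref{strichartz} takes care of every term in which no weight of the first kind appears.

In the remaining terms we decompose into the pieces $Q_M$ with $M\geq K$. Put
$$\gamma_M=M^{-\frac1{2q}}\log(2+MT),\qquad\text{so that}\qquad\sum_{M\geq K}\gamma_M\lesssim_K\log(2+T).$$
Let $V$ be of the first kind, and consider the operator
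$$A_M\varphi=V^{1/2}e^{-it|\nabla|}|\nabla|^{-1/2}Q_M\varphi$$
from $L^2(\R^n)$ to $L^2(S)$. Lemma \ref{tomas} with $\Sigma=\R$ applies to $A_MA_M^*$, and with \eqref{bracket} it gives $\|A_M\|\lesssim\gamma_M$. Summing in $M$, we bound the weighted norm of the free term when $V_1$ is of the first kind. Applying $A_M^*$ to $1_{[0,t]}G$ and summing, we bound the $\dot H^{1/2}$ norm of the integral term when $V_2$ is of the first kind.

There remains the weighted norm of the integral term when at least one of $V_1,V_2$ is of the first kind. Then $[V_1]_M[V_2]_M\lesssim_KM^{-1}$ by \eqref{bracket}. Lemma \ref{tomas} with $\Sigma=[0,\infty)$ bounds the piece of frequency $M$ by $C_K\gamma_M\|G\|_{L^2}$, and we sum once more. This proves \eqref{lin1}. For \eqref{lin2}, take $G=|b|^{(p-1)/2}w'$.
\end{proof}

\section{Proof of Theorem \ref{almost}}\label{proof-sec}

Implicit constants may now depend on $p,s,k$, and $\delta$ is small in terms of these. Put
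$$\Lambda=\log(1/\delta),\qquad\mu=\delta^{\frac2{p+1}}.$$
Since $p\geq3$, we have $\mu\geq\delta^{1/2}$ and $\mu^{p-1}\leq\delta$. Fix a power of two $\kappa$ with $2p\kappa\leq1/4$, and for $j\geq0$ let
$$a_j=P_{\kappa^j}u,\qquad h_j=u-a_j .$$
Thus $a_0=v$ and $h_0=(1-P)u$. The function $a_{j+1}^p$ has Fourier support in $\{|\xi|\leq\kappa^j\}$, so
\begin{equation}\label{h-eq}
\Box h_j=-(1-P_{\kappa^j})(u^p)=-(1-P_{\kappa^j})(u^p-a_{j+1}^p).
\end{equation}

Suppose that for some $T\leq\delta^{-k}$
\begin{equation}\label{boot}
I(T)\leq\delta^{5/2},\qquad\|h_0\|_{L^r(S)}+\|h_0\|_{L^{p+1}(S)}\leq\mu .
\end{equation}
We will show that both inequalities then hold with an extra factor $1/2$ on the right, and that \eqref{high-concl} holds on $[0,T]$. The left sides in \eqref{boot} are continuous in $T$ and vanish at $T=0$. It will follow that \eqref{boot} holds for $T=\delta^{-k}$, and Lemma \ref{flux} then gives \eqref{low-concl}.

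By \eqref{small}, \eqref{boot} and Lemma \ref{flux}, we have $E(v[t])\leq2\delta^2$ on $[0,T]$ and $\|v\|_\FF+\|v_t\|_\FF\lesssim\mu$. Since $u=v+h_0$, and the operators $P_M$ are uniformly bounded on $Y$,
\begin{equation}\label{Y-bound}
\|u\|_Y+\|a_j\|_Y+\|h_j\|_Y+\|v_t\|_Y\lesssim\mu .
\end{equation}
Note also that $\log(2+T)\lesssim\Lambda$.

\subsection{Descent in frequency}
We first show that
\begin{equation}\label{h-bound}
\|h_0\|_X+\|h_1\|_X\lesssim\Lambda\delta .
\end{equation}
Let $J=2k+3$. For $1\leq j\leq J$ we have $h_j=h_0+(1-P_{\kappa^j})v$, and the last term has frequencies between $\kappa^J$ and $2$. So \eqref{small} gives $\|h_j[0]\|_{\dHH^{1/2}}\lesssim\delta$ for $0\leq j\leq J$.

At the lowest frequency a crude bound is enough. We have
$$\int_S|u|^{p+1}\lesssim T\delta^2+\mu^{p+1}\lesssim\delta^{-k}.$$
Apply \eqref{lin1} to the first form of \eqref{h-eq}, with $b=u$ and $G=|u|^{(p+1)/2}$. This gives $\|h_J\|_X\lesssim\Lambda\delta^{-k}$.

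For $j<J$ we use the second form of \eqref{h-eq}, together with
$$|u^p-a_{j+1}^p|\lesssim(|u|+|a_{j+1}|)^{p-1}|h_{j+1}| .$$
By \eqref{lin2} and \eqref{Y-bound},
$$\|h_j\|_X\leq C\Lambda\delta+C\Lambda\mu^{p-1}\|h_{j+1}\|_X\leq C\Lambda\delta+\delta^{1/2}\|h_{j+1}\|_X .$$
Iterating, we find $\|h_1\|_X\lesssim\Lambda\delta+\delta^{(J-1)/2}\Lambda\delta^{-k}\lesssim\Lambda\delta$. One more step proves \eqref{h-bound}.

\subsection{Regularity of the high frequencies}
From now on write $a=a_1$ and $h=h_1$. Since $Pa=a$,
$$u=a+h,\qquad v=a+Ph,\qquad h=h_0+Ph .$$
For $y\in\R^n\setminus\{0\}$ let $D_yw(t,x)=w(t,x+y)-w(t,x)$, and let $\nu=\min(1,|y|)$. The kernel of $D_yP$ has $L^1$ norm $O(\nu)$, so
\begin{equation}\label{diff}
\|D_ya\|_Y\lesssim\nu\mu,\qquad\|D_yh\|_Z\leq\|D_yh_0\|_Z+C\nu\|h\|_Z .
\end{equation}

We can write $u^p-a^p=h\,\Gamma(u,a)$, where $\Gamma$ is a homogeneous polynomial of degree $p-1$. Let $B$ be the sum of $|u|$, $|a|$ and their translates by $y$, and let $b=B+\nu^{-1}|D_ya|$. Then $\|b\|_Y\lesssim\mu$, and
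$$|D_y(u^p-a^p)|\lesssim B^{p-1}|D_yh|+B^{p-2}|D_ya||h|\lesssim b^{p-1}\big(|D_yh|+\nu|h|\big).$$
Apply $D_y$ to \eqref{h-eq} with $j=0$, and use \eqref{lin2}, \eqref{h-bound} and \eqref{diff}. We get
$$\|D_yh_0\|_X\lesssim\Lambda\|D_yh_0[0]\|_{\dHH^{1/2}}+\Lambda\delta\big(\|D_yh_0\|_X+\nu\Lambda\delta\big).$$
The norm $\|D_yh_0\|_X$ is finite by \eqref{h-bound}, so it can be absorbed on the left:
\begin{equation}\label{diff-bound}
\|D_yh_0\|_X\lesssim\Lambda\big(\|D_yh_0[0]\|_{\dHH^{1/2}}+\delta\min(1,|y|)\big).
\end{equation}

Since $0<s-\frac12<1$, Plancherel's theorem gives
$$\int\|D_yw[t]\|_{\dHH^{1/2}}^2\,\frac{dy}{|y|^{n+2s-1}}=c\,\|w[t]\|_{\dHH^s}^2 ,$$
and $\min(1,|y|)^2$ is integrable against the same measure. Thus \eqref{diff-bound} and \eqref{small} imply \eqref{high-concl} on $[0,T]$.

They also imply $\|D_yh_0\|_X\lesssim\Lambda\delta|y|^{s-1/2}$. The kernel of $Q_M$ has mean zero, so $Q_Mh_0$ is an integral of differences $D_yh_0$ against this kernel. Hence $\|Q_Mh_0\|_X\lesssim\Lambda\delta M^{1/2-s}$. By \eqref{Z-str} and Bernstein's inequality,
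$$\|Q_Mh_0\|_{L^{r_0}}\lesssim\Lambda\delta M^{\frac12-s},\qquad\|Q_Mh_0\|_{L^\infty}\lesssim\Lambda\delta M^{\frac n2-s}.$$
Interpolating, and recalling that $\frac{n+1}r=\frac2{p-1}$, we obtain for $r_0\leq\ell\leq r$ and $M\geq1$
$$\|Q_Mh_0\|_{L^\ell}\lesssim\Lambda\delta M^{\frac n2-\frac{n+1}\ell-s}\leq\Lambda\delta M^{s_c-s}.$$
This is summable because $s>s_c$. Therefore
$$\|h_0\|_{L^r}+\|h_0\|_{L^{p+1}}\leq C\Lambda\delta\leq\mu/2,$$
which improves the second inequality in \eqref{boot}.

\subsection{The commutator}
It remains to estimate $I(T)$. Let
$$\mathcal N(a,h)=\sum_{l=2}^p\binom pl a^{p-l}h^l .$$
Insert $v=a+Ph$ and $u=a+h$ in \eqref{v-eq}. Since $P(a^p)=a^p$, we have $R=R_1+R_2$ with
$$R_1=p\big(a^{p-1}Ph-P(a^{p-1}h)\big),\qquad R_2=\mathcal N(a,Ph)-P\mathcal N(a,h).$$
The spatial Fourier transform of the commutator $R_1$ is a constant multiple of
$$\int\big(m(\eta)-m(\xi)\big)\,\widehat{a^{p-1}}(\xi-\eta)\,\hat h(\eta)\,d\eta .$$
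Here $|\xi-\eta|\leq1/4$, so the integral vanishes when $|\xi|\leq3/4$. It follows that $a_tR_1$ has no frequencies in $\{|\xi|\leq1/2\}$, and so $\rho*(a_tR_1)=0$. As $v_t=a_t+Ph_t$, we are left with
$$I(T)\leq\|(Ph_t)R_1\|_{L^1}+\|v_tR_2\|_{L^1}.$$

Write each outer operator $P$ in $R_1$ and $R_2$ as an integral of translations. The right side then consists of products of $p+1$ factors, at least two of which are translates of $h$, $Ph$ or $Ph_t$. We place two such factors in $Z$, including $Ph_t$ whenever it occurs. The kernel of $|\nabla|P$ is integrable, so \eqref{h-bound} gives
$$\|h\|_Z+\|Ph\|_Z+\|Ph_t\|_Z\lesssim\|h\|_X\lesssim\Lambda\delta .$$
The other $p-1$ factors are translates of $a$, $h$, $Ph$ or $v_t$, and have $Y$ norm $O(\mu)$ by \eqref{Y-bound}. From \eqref{product} we conclude that
$$I(T)\leq C\mu^{p-1}\Lambda^2\delta^2\leq C\Lambda^2\delta^3\leq\tfrac12\delta^{5/2}.$$
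This improves the first inequality in \eqref{boot}, and completes the proof of Theorems \ref{almost} and \ref{main}. \qed

\section{Scattering in the conformal cases}\label{scatter-sec}

We now prove Theorem \ref{scatter}. Here $p=\frac{n+3}{n-1}$, so that $r_0=r=p+1$, and we may assume $1/2<s<1$.

We use the Penrose compactification; see \cite{Ch}. Let $\tilde t$ be the time coordinate on $\R\times S^n$, and let $\theta$ be the distance to a chosen pole of $S^n$. The relations $\tilde t\pm\theta=2\arctan(t\pm|x|)$, with the angular variables unchanged, identify $\R^{n+1}$ conformally with $\{|\tilde t|+\theta<\pi\}$. If
$$u=(\cos\tilde t+\cos\theta)^{\frac{n-1}2}w,$$
then \eqref{nlw} becomes
\begin{equation}\label{cyl}
\Big(\partial_{\tilde t}^2-\Delta_{S^n}+\frac{(n-1)^2}4\Big)w+w^p=0,
\end{equation}
and $u$ and $w$ have the same $L^{p+1}$ norm on corresponding regions. The slice $t=0$ is mapped into $\tilde t=0$ by stereographic projection. On any fixed ball of $\R^n$, the two sets of Cauchy data thus differ by a smooth change of variables and smooth positive factors. Equation \eqref{cyl} is defocusing and energy-subcritical, so its smooth solutions are global.

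\begin{lemma}\label{cyl-lemma}
Let $w$ be a smooth solution of \eqref{cyl} with $\|w[0]\|_{\HH^s(S^n)}\leq A$. Then
$$\|w\|_{L^{p+1}([0,1]\times S^n)}+\|w[1]\|_{\HH^s(S^n)}\leq C(A).$$
\end{lemma}

\begin{proof}
Since $\pi/2>1$, finitely many cones $\{0\leq\tilde t\leq\frac\pi2-\theta\}$, taken about different poles, cover $[0,1]\times S^n$. Each of them corresponds to the cone $\{0\leq t\leq1-|x|\}$ in Minkowski space. Transfer the data of $w$ to $\R^n$ and multiply them by a fixed cutoff equal to $1$ on $\{|x|\leq2\}$. The new data have $\HH^s$ norm $O(A)$. By \eqref{apriori} and Proposition \ref{local}, the resulting solution of \eqref{nlw} has norm at most $C(A)$ in $L^{p+1}([0,1]\times\R^n)$. It agrees with the transform of $w$ in the cone, by finite speed of propagation. This proves the first bound.

The second bound is the usual persistence of regularity. On time intervals of length at most $1$, the analogue of \eqref{strichartz} holds for the linear part of \eqref{cyl}, with inhomogeneous Sobolev norms \cite{Ka}. Apply it to $W=(1-\Delta_{S^n})^{\frac12(s-\frac12)}w$ on an interval $[t_1,t_2]$. By the fractional Leibniz rule,
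$$\|w[\cdot]\|_{L^\infty\HH^s}+\|W\|_{L^{p+1}}\lesssim\|w[t_1]\|_{\HH^s}+\|w\|_{L^{p+1}}^{p-1}\|W\|_{L^{p+1}} .$$
By the first bound, $[0,1]$ can be divided into at most $C(A)$ intervals on each of which the last term can be absorbed. Iterating over these intervals gives the claim.
\end{proof}

Let $u$ have compactly supported data in $\HH^s$, and let $u^{(i)}$ be the smooth solutions obtained by mollifying the data. Their data are supported in a fixed ball, so the transformed data are smooth on $S^n$ and bounded in $\HH^s(S^n)$. Four applications of Lemma \ref{cyl-lemma} in each time direction cover $[-\pi,\pi]\times S^n$. Hence the $u^{(i)}$ are bounded in $L^{p+1}(\R^{n+1})$. They converge to $u$ on bounded time intervals by Theorem \ref{main}, so $u\in L^{p+1}(\R^{n+1})$.

In particular $u^p\in L^{r_0'}(\R^{n+1})$. The data of $u$ lie in $\dHH^{1/2}$, because they are compactly supported and $n\geq2$. Let $\psi=u+i|\nabla|^{-1}u_t$. By \eqref{strichartz},
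$$\|e^{it_2|\nabla|}\psi(t_2)-e^{it_1|\nabla|}\psi(t_1)\|_{\dot H^{1/2}}\lesssim\|u\|_{L^{p+1}([t_1,t_2]\times\R^n)}^p .$$
So $e^{it|\nabla|}\psi(t)$ converges in $\dot H^{1/2}$ as $t\to\pm\infty$, and the limits determine the free waves $u_\pm$. This proves Theorem \ref{scatter}. \qed

\end{document}
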